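\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[algo2e,ruled]{algorithm2e}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{table}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hPi}{\widehat{\Pi}}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\vrad}{vrad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
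\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Approximating the Volume Radius of a Polytope\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The volume of a polytope can be approximated in randomized polynomial time, but
the known algorithms are slower than linear programming by large powers of the
dimension. Faster methods based on ellipsoids lose a factor in the volume radius
that grows with the size of the input.
We give an approximation scheme for the volume radius that is as fast as linear
programming. For a polytope in $\R^d$ described by $m$ inequalities or by $m$
points, it finds the volume within a factor $e^{\eps d}$ by solving
$(\eps^{-1}\log m)^{\cO(1)}$ linear programs. For fixed $\eps$ and polynomial
aspect ratio it takes $\tO(md+d^{2.5})$ operations, which is nearly linear in
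the size of a dense input when $m\geq d^{1.5}$. No symmetry, warm start or
prior rounding is assumed. Conversely, we show that any constant-factor
approximation of the volume radius decides the feasibility of linear inequalities.
The method never locates the centroid. It runs a short Langevin chain on a
higher-order difference body, after a rounding step that may fail in a small
fraction of the directions.

\paragraph{Keywords:}
volume computation, polytopes, linear programming, difference body,
Langevin Monte Carlo, Lewis weights.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the computation of the volume of a full-dimensional polytope
$K\subset\R^d$ given in one of the two forms
\begin{equation}\label{eq:forms}
K=\{x:\ip{a_i}{x}\leq b_i,\ i=1,\ldots,m\}
\qquad\text{or}\qquad K=\conv\{v_1,\ldots,v_m\}.
\end{equation}
We call these the inequality form and the vertex form. Volume scales as the
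$d$th power of length, and it is commonly normalized to the \emph{volume radius}
\[
\vrad(K)=\bigl(\vol K/\vol B_2^d\bigr)^{1/d},
\]
where $B_2^d$ is the Euclidean unit ball. We seek a number $\hat v$ such that
\begin{equation}\label{eq:goal}
e^{-\eps}\vrad(K)\leq\hat v\leq e^{\eps}\vrad(K).
\end{equation}
Equivalently, we want the entropy per coordinate of the uniform distribution on
$K$, with additive error $\eps$.

Exact computation of the volume is \#P-hard \cite{DF88}. Dyer, Frieze and Kannan
\cite{DFK91} gave the first randomized polynomial-time approximation, and the
exponent of its running time has been reduced many times since. All of the
resulting algorithms take a number of random-walk steps that is polynomial in
$d$. Optimization over $K$ has come much further: a dense linear program with $m$
constraints and $d$ variables can be solved in $\tO(md+d^{2.5})$ operations
\cite{BLL21}. This raises the question of whether the volume admits an
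approximation scheme at the same cost.

In this paper we answer the question affirmatively for the guarantee
\eqref{eq:goal} and for both forms in \eqref{eq:forms}. We count arithmetic
operations on real numbers, and we make the usual assumption on the input.

\begin{assumption}\label{ass:input}
A number $r>0$ is given with $rB_2^d\subseteq K\subseteq B_2^d$. In the
inequality form, $|a_i|=1$ and $b_i\leq1$ for all $i$.
\end{assumption}

The outer radius $1$ is a choice of scale, and inequalities with $b_i>1$ are
redundant and can be removed. We write $|\cdot|$ for the Euclidean norm and set
\[
L=\log(2/r),\qquad q=\lceil\log(48m)\rceil .
\]
The notation $\tO$ hides powers of $\log m$, $\log(1/\eps)$ and $\log(1+L)$.
The exponent of matrix multiplication is $\omega<2.5$.

\subsection{Related works}

Lov\'asz and Vempala \cite{LV06} approximate the volume of a convex body with
$\tO(d^4)$ membership queries. Cousins and Vempala \cite{CV18} need $\tO(d^3)$
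queries for a well-rounded body, and Jia, Laddha, Lee and Vempala \cite{JLLV}
need $\tO(d^{3.5})$ in general. For the inequality form the queries can be
amortized \cite{MV19,JLLV}, or replaced by steps adapted to a barrier \cite{LV18}.
The recent sampler of Gu, Shi, Tian and Yang \cite{GSTY26} produces one nearly
uniform point in $\tO(m^2d^{\omega-1})$ operations. For the vertex form, each
step of a walk already requires linear programming \cite{CEF19}.
Table~\ref{tab:compare} collects the resulting bounds. The random-walk methods
achieve a much stronger guarantee than \eqref{eq:goal}, but we know of no earlier
method that is faster when only \eqref{eq:goal} is required.

\begin{table}[t]
\renewcommand{\arraystretch}{1.3}
\centering
\begin{tabular}{|l|l|c|c|}
\hline
Method & Input & Factor on $\vol K$ & Operations\\ \hline
Annealing \cite{LV06} & inequalities & $1+\eps$ & $md^{5}$\\ \hline
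Amortized ball walk \cite{MV19} & inequalities & $1+\eps$ & $md^{4.5}$\\ \hline
Faster rounding \cite{JLLV} & inequalities & $1+\eps$ & $md^{3.69}$\\ \hline
Riemannian HMC \cite{LV18} & inequalities & $1+\eps$ & $m^2d^{\omega-1/3}$\\ \hline
\cite{JLLV} with \cite{BLL21} & vertices & $1+\eps$ & $d^{3.5}(md+d^{2.5})$\\ \hline
John ellipsoid \cite{CCLY19,CLM15} & inequalities, $K=-K$ & $\cO(\log m)^{d/2}$ & $md+d^{\omega}$\\ \hline
This paper & either form & $e^{\eps d}$ & $md+d^{2.5}$\\ \hline
\end{tabular}
\caption{Volume approximation for fixed $\eps$, up to powers of $\log m$ and $L$.
The exponent $3.69$ is the one tabulated in \cite{GSTY26}.}
\label{tab:compare}
\end{table}

A second line of work accepts an error that is exponential in the dimension.
The John ellipsoid of a symmetric polytope can be approximated quickly
\cite{CCLY19}, and it determines the volume radius within $\cO(\sqrt{\log m})$.
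Barvinok and Rudelson \cite{BR21} estimate the volume of a section of the
orthant within a factor exponential in its codimension. Dadush and Vempala
\cite{DV13} achieve \eqref{eq:goal} deterministically for symmetric bodies, in
time exponential in $d$. A recent preprint \cite{GLS26} obtains deterministic
bounds for explicit polytopes from Gaussian least squares. For $m=d^2$, for
example, it gives a constant factor on the volume radius in quasi-polynomial time.

The closest work in technique uses Langevin chains with projections. Bubeck, Eldan
and Lehec \cite{BEL18} analyzed the projected chain. Brosse, Durmus, Moulines and
Pereyra \cite{BDMP17} replaced the constraint by a squared distance, as we do,
and applied the chain to volume estimation. Their bounds are in total variation
and are polynomial in the dimension.

\subsection{Contributions and outline}

We obtain \eqref{eq:goal} from $(\eps^{-1}\log m)^{\cO(1)}$ linear programs
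(Theorem~\ref{thm:main}). Their number depends on neither $d$ nor $r$. The total
cost is $\tO\bigl((md+d^{2.5})L^2\eps^{-c}\bigr)$ for an absolute constant $c$.
We also give a reduction in the opposite direction
(Proposition~\ref{prop:converse}). In the inequality form, therefore, this cost
cannot be reduced by a polynomial factor without a faster test of linear
feasibility.

There are two obstacles to such a bound. The first is that isotropic rounding
needs at least $d$ samples. We show that a weaker rounding suffices, in which
$\cO(\eps d/\log m)$ directions may remain far too long, and that Lewis weights
and a few linear programs produce it. The second is that the centroid may lie far
from the center of the rounding ellipsoid, so that a short chain cannot reach it.
We avoid this by working with the differences $y_1-y_0,\ldots,y_p-y_0$ of $p+1$
points of $K$. They fill Schneider's difference body of order $p$ \cite{Sch70},
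whose volume radius determines that of $K$ as $p$ grows. The chain moves only the
differences, and each projection chooses the base point $y_0$ afresh.

We do not approximate the volume itself within a factor $1+\eps$. Whether this is
possible in nearly linear time remains open.

Section~\ref{sec:estimator} presents and analyzes the estimator for a body that
has been rounded. Section~\ref{sec:rounding} constructs the rounding for each of
the two input forms. Section~\ref{sec:complexity} combines them and proves the
converse reduction.

\section{Langevin estimation on the difference body}\label{sec:estimator}

This section describes the estimator, bounds its error, and then explains how its
projections are computed. We begin with the notion of rounding that it needs.
Below, $G$ is a standard Gaussian vector, and $\|\cdot\|_S$ is the norm whose
unit ball is $S$.

\begin{definition}\label{def:round}
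Let $\gamma\geq1$ and $0<\delta\leq1/32$. A convex body $P\subset\R^d$ is
\emph{$(\gamma,\delta)$-round} if
\begin{itemize}
\item[(R1)] it contains a translate of a symmetric convex body $S$ with
$\E\|G\|_S\leq\gamma$, and
\item[(R2)] it contains a measurable set $A$ with $\diam A\leq\sqrt{\delta d}$
and $\vol A\geq e^{-\delta d}\vol P$.
\end{itemize}
\end{definition}

The estimator is told the location of neither set. Fix the parameters
\begin{equation}\label{eq:params}
p=\Bigl\lceil\frac{4}{\delta^2}\Bigr\rceil,\quad N=pd,\quad
\kappa=\Bigl(\frac{2p\gamma}{\delta}\Bigr)^2,\quad
\zeta=\frac{\delta}{30\kappa^2},\quad
M=\Bigl\lceil\frac{\kappa^2}{\delta^2}\Bigr\rceil,\quad
n=\Bigl\lceil\frac{2\log(1/\zeta)}{\zeta^2}\Bigr\rceil .
\end{equation}
The difference body of order $p$ is the convex set
\[
Q=\{(y_1-y_0,\ldots,y_p-y_0):y_0,\ldots,y_p\in P\}\subset\R^N .
\]
It contains the origin. Let $\Pi$ be the Euclidean projection onto $Q$, and define
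\[
V(u)=\frac{\kappa}{2}|u-\Pi(u)|^2,\qquad
Z=\int_{\R^N}e^{-V(u)-|u|^2/2}\,du .
\]
For $t\in[0,1]$, let $\pi_t$ be the probability measure with density proportional
to $e^{-U_t}$, where $U_t(u)=|u|^2/2+tV(u)$. Algorithm~\ref{alg:estimate} estimates
$\log Z$ by integrating along this family, as in path sampling \cite{GM98}.
It accesses $Q$ only through an approximate projection $\hPi$ satisfying
\begin{equation}\label{eq:proj}
|\hPi(u)-\Pi(u)|\leq\zeta\bigl(|u|+\sqrt N\bigr).
\end{equation}

\begin{algorithm2e}[t]
\caption{Volume estimator for a round body.}\label{alg:estimate}
{\it Input:} a routine $\hPi$ satisfying \eqref{eq:proj}, and the parameters \eqref{eq:params}.\\
Set $h=\zeta^2$.\\
\For{$j=1,\ldots,M$}{
Set $t=j/M$ and $Y_0=0$.\\
\For{$k=0,\ldots,n-1$}{
Draw a fresh standard Gaussian $G_k\in\R^N$.\\
$Y_{k+1}=Y_k-h\bigl(Y_k+t\kappa(Y_k-\hPi(Y_k))\bigr)+\sqrt{2h}\,G_k$.}
$\widehat V_j=\frac{\kappa}{2}|Y_n-\hPi(Y_n)|^2$.}
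{\it Output:} $\widehat E=\frac12\log(2\pi)-\frac{1}{NM}\sum_{j=1}^M\widehat V_j$.
\end{algorithm2e}

Two features of the algorithm keep its length independent of the dimension.
All errors are measured in mean square against the scale $\sqrt N$, so the step
size does not shrink with $N$. Also, the tolerance in \eqref{eq:proj} is relative
to the size of the current iterate, which lets us compute $\hPi$ by a linear
program with few breakpoints.

\subsection{Error analysis}

We first compare the volumes of $Q$ and $P$. The next bound is a weak form of
Schneider's inequality \cite{Sch70}, which extends that of Rogers and Shephard.
A short proof is included in Appendix~\ref{app:schneider}.

\begin{lemma}\label{lem:schneider}
For every convex body $P\subset\R^d$, $\ \vol Q\leq(e(p+1))^d(\vol P)^p$.
\end{lemma}

The following lemma shows that $Z$ encodes the volume radius. Its upper bound is
an estimate of the Wills functional in Hadwiger's integral form \cite{Had75}.

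\begin{lemma}\label{lem:Z}
If $P$ is $(\gamma,\delta)$-round, then
$\bigl|\frac1N\log Z-\frac1d\log\vol P\bigr|\leq2\delta$.
\end{lemma}

\begin{proof}
Choose $y_0\in A$. The set $(A-y_0)^p$ lies in $Q$, and its points satisfy
$|u|^2\leq\delta N$. Hence
\[
Z\geq e^{-\delta N/2}(\vol A)^p\geq e^{-3\delta N/2}(\vol P)^p .
\]

For the upper bound, take $y_0$ to be the center of the translate of $S$. This
shows that $S^p\subseteq Q$. Put $\eta=\kappa^{-1/2}=\delta/(2p\gamma)$ and
$C=\delta S^p$, and let $G$ be standard Gaussian in $\R^N$. Each of the $p$ blocks
of $G$ has $S$-norm above $2p\gamma$ with probability at most $1/(2p)$. Therefore
$\Prob(\eta G\in C)\geq1/2$. Since $C$ is symmetric, every $w\in\R^N$ satisfies
\[
\Prob(\eta G\in w+C)
=e^{-|w|^2/(2\eta^2)}\,\E\bigl[\mathbf 1_{\{\eta G\in C\}}\cosh(\ip{w}{G}/\eta)\bigr]
\geq\tfrac12e^{-\kappa|w|^2/2}.
\]
Apply this with $w=\Pi(u)-u$. As $\Pi(u)+C\subseteq(1+\delta)Q$, we get
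\[
e^{-V(u)}\leq2\,\Prob\bigl(u+\eta G\in(1+\delta)Q\bigr).
\]
Integration over $u$ gives $Z\leq2(1+\delta)^N\vol Q$. By Lemma~\ref{lem:schneider},
\[
\log Z\leq p\log\vol P+\delta N+d\log(2e(p+1)).
\]
Finally, $\log(2e(p+1))\leq2\sqrt p\leq\delta p$, because $p\geq4/\delta^2\geq4$.
\end{proof}

The last ingredient controls the inner loop. Its proof, in
Appendix~\ref{app:langevin}, is the synchronous coupling used by Dalalyan and
Karagulyan \cite{DK19} for inexact gradients.

\begin{lemma}\label{lem:langevin}
If $X\sim\pi_t$, then $\E|X|^2\leq N$. Moreover, the variables $\widehat V_j$ of
Algorithm~\ref{alg:estimate} can be coupled with independent vectors
$X_j\sim\pi_{j/M}$ so that $\E|\widehat V_j-V(X_j)|\leq\delta N$ for every $j$.
\end{lemma}

We can now state the guarantee of the estimator.

\begin{theorem}[Dimension-free estimation]\label{thm:estimate}
Let $P$ be $(\gamma,\delta)$-round. Algorithm~\ref{alg:estimate} makes
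$M(n+1)=(\gamma/\delta)^{\cO(1)}$ calls to $\hPi$, and with probability at least $9/10$,
\[
\Bigl|\widehat E-\frac1d\log\vol P\Bigr|\leq32\delta .
\]
\end{theorem}

\begin{proof}
Let $f(t)=\E_{\pi_t}V$. Differentiating $\log\int e^{-U_t}$ twice shows that
\[
\log Z=\frac N2\log(2\pi)-\int_0^1f(t)\,dt,\qquad f'(t)=-\Var_{\pi_t}V\leq0 .
\]
Since $0\in Q$, we have $|u-\Pi(u)|\leq|u|$, and so $0\leq f\leq\kappa N/2$.
By monotonicity,
\[
\Bigl|\frac1M\sum_{j=1}^Mf(j/M)-\int_0^1f(t)\,dt\Bigr|\leq\frac{\kappa N}{2M}\leq\delta N .
\]
The potential $U_t$ is $1$-strongly convex, and $\nabla V(u)=\kappa(u-\Pi(u))$.
The Poincar\'e inequality for strongly log-concave measures \cite{BL76} gives
\[
\Var_{\pi_t}V\leq\E_{\pi_t}|\nabla V|^2\leq\kappa^2N .
\]
The $X_j$ are independent, so
\[
\E\Bigl|\frac1M\sum_{j=1}^M\bigl(V(X_j)-f(j/M)\bigr)\Bigr|\leq\kappa\sqrt{N/M}\leq\delta N .
\]
Adding the error from Lemma~\ref{lem:langevin}, we obtain
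$\E|\widehat E-\frac1N\log Z|\leq3\delta$. By Markov's inequality, this difference
is at most $30\delta$ with probability at least $9/10$. Lemma~\ref{lem:Z}
completes the proof.
\end{proof}

\subsection{Bounding the cost of a projection}

We apply the estimator to $P=TK$, where $T$ is an invertible $d\times d$ matrix.
Every optimization problem in the paper is an instance of the next lemma.
Appendix~\ref{app:lp} derives it from the solver of \cite{BLL21}.

\begin{lemma}\label{lem:lp}
Let $K$ satisfy Assumption~\ref{ass:input}, and let
$\varphi(y)=\sum_{j=1}^{J_0}\varphi_j(\ip{c_j}{y})$ for $y\in K^k$. Suppose that each
$\varphi_j$ is convex and piecewise linear with at most $J$ pieces. Suppose that
the slopes, the breakpoints and the entries of the $c_j$ are at most $W\geq1$ in
absolute value. In the vertex form, suppose also that $J_0\leq kd$ and that the
breakpoints of each $\varphi_j$ are at least $1/W$ apart. Then, for $\nu>0$, one
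linear program yields with high probability a point $y\in K^k$ with
$\varphi(y)\leq\min_{K^k}\varphi+\nu$, in
\[
\tO\Bigl(\bigl((km+J_0J)kd+(kd)^{2.5}\bigr)\log\frac{2kmJ_0JW}{r\min\{\nu,1\}}\Bigr)
\]
operations.
\end{lemma}

\begin{lemma}\label{lem:projection}
Let $P=TK$, and suppose that $\diam P\leq e^{2q}$. Then a point $\hPi(u)$ satisfying
\eqref{eq:proj} can be computed with high probability by one linear program, in
$\tO\bigl((md+d^{2.5})L\bigr)\cdot(q\gamma/\delta)^{\cO(1)}$ operations.
\end{lemma}

\begin{proof}
All points of $Q$ have norm at most $D=\sqrt p\,e^{2q}$. If $|u|>D/\zeta$, then
$\hPi(u)=0$ satisfies \eqref{eq:proj}. Otherwise, let $\psi$ be the even piecewise
linear function that interpolates $t^2$ at $0$ and at the points
$\zeta(1+\zeta)^j$, $j\geq0$, up to the first one beyond $2D/\zeta$. Extend it
linearly. It has $\cO(\zeta^{-1}\log(D/\zeta))$ pieces, and
\[
t^2\leq\psi(t)\leq t^2+\frac{\zeta^2}{4}(1+t^2)\qquad\text{for }|t|\leq2D/\zeta .
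\]
Write $v\in Q$ as $(T(y_1-y_0),\ldots,T(y_p-y_0))$ with $y\in K^{p+1}$. Use
Lemma~\ref{lem:lp} to minimize $\sum_{l=1}^N\psi(u_l-v_l)$ with $\nu=\zeta^2N/2$.
Since $rB_2^d\subseteq K$, we have $\|T\|\leq e^{2q}/r$, which bounds $W$ and
gives the stated cost. The resulting point $\hat v\in Q$ satisfies
\[
|u-\hat v|^2\leq|u-\Pi(u)|^2+\frac{\zeta^2}{4}(N+|u|^2)+\frac{\zeta^2}{2}N .
\]
On the other hand, $|u-\hat v|^2\geq|u-\Pi(u)|^2+|\hat v-\Pi(u)|^2$, because $Q$
is convex. Hence $|\hat v-\Pi(u)|^2\leq\zeta^2(N+|u|^2)$.
\end{proof}

\section{Rounding in most directions}\label{sec:rounding}

The goal of this section is the following result.

\begin{theorem}[Rounding]\label{thm:round}
Let $K$ satisfy Assumption~\ref{ass:input}, in either form. Let $0<\delta\leq1/32$
and $\gamma=10^5q^{3/2}\delta^{-2}$. With high probability, one can compute an
invertible triangular matrix $T$ such that $TK$ is $(\gamma,\delta)$-round and
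$\diam(TK)\leq e^{2q}$. This takes $(q/\delta)^{\cO(1)}$ linear programs and
$\tO\bigl((md+d^{2.5})L^2\bigr)\cdot\delta^{-\cO(1)}$ operations.
\end{theorem}

Both constructions use approximate $\ell_q$ Lewis weights. The version below is
due to Lee \cite[Theorem~5.3.4]{Lee16}; see \cite{AGS24} for this one-sided
formulation. Its cost, and the matrix $\tH$, come from leverage-score sampling
\cite{CLM15}.

\begin{lemma}\label{lem:lewis}
Let $c_1,\ldots,c_m$ span $\R^k$, and let $0<\tau<1$. In
$(mk+k^\omega)(q/\tau)^{\cO(1)}$ operations one can compute, with high probability,
weights $w_i>0$ such that
\begin{equation}\label{eq:lewis}
\sum_iw_i\leq(1+\tau)k,\qquad c_i^TH^{-1}c_i\leq(1+\tau)w_i^{2/q}\quad\text{for all }i,
\end{equation}
where $\mu_i=w_i^{1-2/q}$ and $H=\sum_i\mu_ic_ic_i^T$. For any positive definite
weighted sum $H$ of $m$ outer products in $\R^k$, one can also compute $\tH$ with
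$H\preceq\tH\preceq2H$, with high probability, in $\tO(mk+k^\omega)$ operations.
\end{lemma}

We have $w_i\leq2m\leq e^q$ and $2e^2<15$. Together with H\"older's inequality,
\eqref{eq:lewis} therefore implies
\begin{equation}\label{eq:lewis2}
c_i^TH^{-1}c_i\leq15,\qquad\mu_i\,c_i^TH^{-1}c_i\leq2w_i,\qquad\sum_i\mu_i\leq15k .
\end{equation}
We also use the standard bound $\E\max_{i\leq m}|g_i|\leq\sigma\sqrt{2q}$ for
centered Gaussian variables $g_i$ of variance at most $\sigma^2$.

\subsection{The case of inequalities}

Write $s_i(x)=b_i-\ip{a_i}{x}$ for the slacks. One linear program finds a point at
which no slack is much smaller than its maximum. The proof is in
Appendix~\ref{app:start}.

\begin{lemma}\label{lem:start}
In $\tO((md+d^{2.5})L^2)$ operations one can find, with high probability, a point
$x^0\in K$ with $s_i(x^0)\geq r/2$ and $s_i(y)\leq e^qs_i(x^0)$ for all $y\in K$ and all $i$.
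\end{lemma}

Starting from $x^0$, Algorithm~\ref{alg:round} moves the center as long as a
noticeable share of the Lewis weight can be given much more slack. The cap $B$ in
the objective keeps constraints of small total weight from determining the step.

\begin{algorithm2e}[t]
\caption{Rounding for the inequality form.}\label{alg:round}
{\it Input:} the point $x^0$ of Lemma~\ref{lem:start}, and $\delta$.\\
Set $B=504q/\delta$, $\ \theta=\tau=1/(qB)$, $\ \lambda=\delta/(32B)$ and $x=x^0$.\\
\Repeat{$g(y)<20d$}{
Compute the weights $w$ of Lemma~\ref{lem:lewis} for $c_i=a_i/s_i(x)$.\\
Define $\rho_i(y)=s_i(y)/s_i(x)$ and $g(y)=\sum_iw_i\min\{\rho_i(y),B\}$.\\
Use Lemma~\ref{lem:lp} to find $y\in K$ with $g(y)\geq\max_Kg-d$.\\
\lIf{$g(y)\geq20d$}{replace $x$ by $(1-\theta)x+\theta y$}}
Compute $\tH$ for the last matrix $H=\sum_i\mu_ic_ic_i^T$.\\
{\it Output:} the Cholesky factor $T$ with $T^TT=\lambda^2\tH$.
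\end{algorithm2e}

To measure progress we use a variational form of the Lewis-weight barrier of Lee
and Sidford \cite{LS19}. For $x$ in the interior of $K$, let
\[
\Psi(x)=\inf_{F\succ0}\Bigl\{\frac12\log\det F
+\frac1q\sum_i\Bigl(\frac{a_i^TF^{-1}a_i}{s_i(x)^2}\Bigr)^{q/2}\Bigr\}.
\]

\begin{lemma}\label{lem:descent}
Each move of $x$ in Algorithm~\ref{alg:round} decreases $\Psi$ by at least
$4d/(qB)$. There are at most $q^2B/4$ moves. At all times,
$s_i(x)\geq e^{-q/2}s_i(x^0)$, and hence $\rho_i(y)\leq e^{3q/2}$ for $y\in K$.
\end{lemma}

\begin{proof}
Young's inequality gives $\frac1qt^{q/2}\geq\frac12\mu_it-(\frac12-\frac1q)w_i$
for $t\geq0$. Also, $\log\det F+\tr(F^{-1}H)\geq\log\det H+d$ for every $F\succ0$.
Using $\sum_iw_i\leq(1+\tau)d$, we obtain
\begin{equation}\label{eq:psi-lower}
\Psi(x)\geq\frac12\log\det H+\frac dq-\frac{\tau d}{2}.
\end{equation}
In particular, $\Psi(x)$ is finite. Let $x'=(1-\theta)x+\theta y$. Taking $F=H$ and
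using \eqref{eq:lewis} gives
\begin{equation}\label{eq:psi-upper}
\Psi(x')\leq\frac12\log\det H+\frac{(1+\tau)^{q/2}}{q}\sum_iw_i\Bigl(\frac{s_i(x)}{s_i(x')}\Bigr)^q .
\end{equation}
Put $\beta_i=\min\{\rho_i(y),B\}$ and $z_i=(\beta_i-1)/B\in[-1/B,1]$. Then
$s_i(x')/s_i(x)\geq1+z_i/q$, and Bernoulli's inequality yields
\[
\Bigl(\frac{s_i(x)}{s_i(x')}\Bigr)^q\leq\frac1{1+z_i}\leq1+\frac2B-\frac{\beta_i}{2B}.
\]
The last step uses $1/(1+z)\leq1-z/2$ on $[0,1]$ and $1/(1+z)\leq1-2z$ on $[-1/2,0]$.
Since $\sum_iw_i\beta_i\geq20d$, the sum in \eqref{eq:psi-upper} is at most
\[
(1+\tau)(1+2/B)d-10d/B\leq(1-6/B)d .
\]
Moreover, $(1+\tau)^{q/2}\leq1+1/B$. Thus
$\Psi(x')\leq\frac12\log\det H+\frac dq(1-5/B)$. Comparison with
\eqref{eq:psi-lower} proves the first claim.

The function $\Psi$ is nonincreasing in each slack, and multiplying all slacks by
$e^q$ subtracts $dq$ from it. By Lemma~\ref{lem:start},
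$\Psi(x)\geq\Psi(x^0)-dq$ throughout the interior of $K$. Hence there are at most
$q^2B/4$ moves. Each move multiplies every slack by at least
$1-\theta\geq e^{-2\theta}$, which proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round} for the inequality form]
The cost follows from Lemmas~\ref{lem:lp}, \ref{lem:lewis}, \ref{lem:start}
and~\ref{lem:descent}. Let $x$, $c_i$, $w_i$ and $H$ be the values in the last
iteration, and write $|u|_H^2=u^THu$.

For (R1), let $S=T\{u:|\ip{c_i}{u}|\leq1\text{ for all }i\}$. Then
$Tx+S\subseteq TK$ and $\|G\|_S=\max_i|\ip{c_i}{T^{-1}G}|$. By \eqref{eq:lewis2},
each of these Gaussian variables has variance at most $15/\lambda^2$. Therefore
\[
\E\|G\|_S\leq6\sqrt q/\lambda=192\cdot504\,q^{3/2}\delta^{-2}\leq\gamma .
\]
Next, every $y\in K$ satisfies
\begin{equation}\label{eq:range}
|y-x|_H^2=\sum_i\mu_i(\rho_i(y)-1)^2\leq15d\,e^{3q}\leq e^{4q}.
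\end{equation}
Since $|Tu|\leq\sqrt2\lambda|u|_H$, this gives $\diam(TK)\leq e^{2q}$.

For (R2), let $X$ be uniform on $K$, with mean $\bar x$ and covariance $\Sigma$.
Define
\[
I=\{i:\rho_i(\bar x)>B\},\qquad H_I=\sum_{i\in I}\mu_ic_ic_i^T .
\]
The stopping rule gives $g(\bar x)\leq21d$, so $\sum_{i\in I}w_i\leq21d/B$. By
\eqref{eq:lewis2}, $\tr(H^{-1}H_I)\leq42d/B$. Choose linear coordinates in which
$H$ is the identity and $H_I$ is diagonal. Call a coordinate \emph{long} if its
diagonal entry in $H_I$ exceeds $1/2$, and \emph{short} otherwise. There are
$k\leq84d/B$ long coordinates. The short part of any vector $u$ satisfies
\[
|u_{\mathrm{short}}|^2\leq2u^T(H-H_I)u=2\sum_{i\notin I}\mu_i\ip{c_i}{u}^2 .
\]
A convex body contains its inertia ellipsoid $\{\bar x+u:u^T\Sigma^{-1}u\leq1\}$
\cite[Theorem~4.1]{KLS95}. For $i\notin I$ this implies
$c_i^T\Sigma c_i\leq\rho_i(\bar x)^2\leq B^2$. Hence
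$\E|(X-\bar x)_{\mathrm{short}}|^2\leq30B^2d$. By Markov's inequality, the set
\[
A_0=\{y\in K:|(y-\bar x)_{\mathrm{short}}|^2\leq120B^2d/\delta\}
\]
has volume at least $(1-\delta/4)\vol K\geq e^{-\delta d/2}\vol K$.

By \eqref{eq:range}, the range of each long coordinate on $K$ is covered by at
most $e^{3q}$ unit intervals. These divide $A_0$ into at most
$e^{3qk}\leq e^{\delta d/2}$ cells. One cell $A_1$ has volume at least
$e^{-\delta d}\vol K$. Its squared diameter in the norm $|\cdot|_H$ is at most
$480B^2d/\delta+k\leq500B^2d/\delta$. The set $A=TA_1$ therefore satisfies
\[
(\diam A)^2\leq1000\lambda^2B^2d/\delta\leq\delta d ,
\]
and (R2) follows.
\end{proof}

\subsection{The case of vertices}

In the vertex form a single computation of weights suffices. The set in (R2) comes
from Maurey's empirical method \cite{Pis81}.

\begin{proof}[Proof of Theorem~\ref{thm:round} for the vertex form]
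Apply Lemma~\ref{lem:lewis} with $\tau=1/2$ to the vectors $(v_i,1)\in\R^{d+1}$. Set
\[
\Omega=\sum_i\mu_i\leq30d,\qquad\bar v=\frac1\Omega\sum_i\mu_iv_i,\qquad
H=\sum_i\mu_i(v_i-\bar v)(v_i-\bar v)^T .
\]
Compute $\tH$ for this $d\times d$ matrix $H$. From its Cholesky factor, form a
triangular $T$ with
\[
T^TT=\lambda^2\tH^{-1},\qquad\lambda=\delta d/(11\sqrt q).
\]

For the analysis, let $z_i=H^{-1/2}(v_i-\bar v)$ and $K'=\conv\{z_1,\ldots,z_m\}$.
Then $\sum_i\mu_iz_i=0$ and $\sum_i\mu_iz_iz_i^T$ is the identity. The quantities in
\eqref{eq:lewis2} are unchanged by the linear map $(v,s)\mapsto(v-s\bar v,s)$, so
$|z_i|^2+1/\Omega\leq15$. The body $TK$ is a translate of $RK'$, where
$R=TH^{1/2}$ has singular values in $[\lambda/\sqrt2,\lambda]$. In particular,
$\diam(TK)\leq2\sqrt{15}\lambda\leq e^{2q}$.

Let $S_0=\{u:|\ip{z_i}{u}|\leq1/\Omega\text{ for all }i\}$. Every $u\in S_0$ can be
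written as
\[
u=\sum_i\mu_i\bigl(\ip{z_i}{u}+1/\Omega\bigr)z_i ,
\]
with nonnegative coefficients that sum to one. So $S_0\subseteq K'$. For
$S=RS_0$ we get
\[
\E\|G\|_S=\Omega\,\E\max_i|\ip{z_i}{R^{-1}G}|
\leq30d\sqrt{60q}/\lambda\leq2600\,q/\delta\leq\gamma ,
\]
which is (R1).

Let $k=\lfloor\delta d/q\rfloor$, and first suppose that $k\geq1$. Any $y\in K'$ is
the mean of a distribution on the points $z_i$. The average of $k$ independent
samples from it has mean squared distance at most $15/k$ from $y$. Thus $K'$ is
covered by $m^k\leq e^{\delta d}$ balls of radius $\sqrt{15/k}$. One of them meets
$K'$ in a set $A_1$ with
\[
\vol A_1\geq e^{-\delta d}\vol K',\qquad(\diam A_1)^2\leq60/k\leq120q/(\delta d).
\]
If $k=0$, then $A_1=K'$ satisfies the first bound, and
$(\diam A_1)^2\leq60\leq120q/(\delta d)$. In either case
$(\diam RA_1)^2\leq120\lambda^2q/(\delta d)\leq\delta d$, which is (R2).
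\end{proof}

\section{Overall complexity and a converse}\label{sec:complexity}

Combining the two preceding sections gives our main result.

\begin{theorem}[Volume radius]\label{thm:main}
Let $K$ be given in either form of \eqref{eq:forms} and satisfy
Assumption~\ref{ass:input}. Let $0<\eps<1$. There is a randomized algorithm whose
output satisfies \eqref{eq:goal} with probability at least $2/3$. It solves
$(\eps^{-1}\log m)^{\cO(1)}$ linear programs and uses
\[
\tO\bigl((md+d^{2.5})\,L^2\,\eps^{-c}\bigr)
\]
arithmetic operations in total, where $c$ is an absolute constant.
\end{theorem}

\begin{remark}
The median of $\cO(\log(1/\vartheta))$ runs fails with probability at most
$\vartheta$. The choice $\eps=d^{-\beta}$ gives the volume within a factor
$\exp(d^{1-\beta})$, at an extra cost factor of $d^{c\beta}$.
\end{remark}

\begin{proof}
Set $\delta=\eps/32$ and compute $T$ by Theorem~\ref{thm:round}. Run
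Algorithm~\ref{alg:estimate} on $P=TK$ with the projections of
Lemma~\ref{lem:projection}, and return
\[
\hat v=e^{\widehat E}\bigl(|\det T|\cdot\vol B_2^d\bigr)^{-1/d}.
\]
Since $\gamma=(q/\delta)^{\cO(1)}$, the number of subroutine calls is
$(q/\eps)^{\cO(1)}$, and their total cost is as stated.

At a logarithmic extra cost, we can make the probability that any subroutine fails
at most $1/10$. For the linear programs this is done by repetition, keeping the
best feasible point. To apply Theorem~\ref{thm:estimate}, consider the process in
which every failed projection is replaced by the exact one. It always satisfies
\eqref{eq:proj}, and it agrees with the actual run when no subroutine fails. Hence
$|\log\hat v-\log\vrad(K)|\leq32\delta=\eps$ with probability at least $4/5$.
\end{proof}

The use of linear programming in Theorem~\ref{thm:main} cannot be avoided, even
for a much weaker guarantee.

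\begin{proposition}\label{prop:converse}
Let $A\in\R^{m\times d}$ have unit rows, let $\|b\|_\infty\leq\sqrt d$, and let
$0<\nu<1$. Consider the task of distinguishing the two cases
\begin{itemize}
\item[(a)] $Ax\leq b$ has a solution in $[-1,1]^d$;
\item[(b)] $Ax\leq b+\nu\mathbf 1$ has no solution in $[-1,1]^d$.
\end{itemize}
It reduces to approximating the volume radii of two polytopes within a factor $2$.
Each has $\cO(m+d)$ inequalities and dimension at most $2d+2$. After rescaling,
each satisfies Assumption~\ref{ass:input} with $L=\cO(\log(2d/\nu))$.
\end{proposition}

\begin{proof}
Put $\eta=\nu/(1000\sqrt d)$ and $D=d+1$, and define
\begin{align*}
P_1&=\{(x,t):Ax-tb\leq\eta\mathbf 1,\ \|x\|_\infty\leq t+\eta,\ t\leq1\}\subset\R^D,\\
P_2&=\{(x,t,z):(x,t)\in P_1,\ z\in\R^D,\ \|z\|_\infty\leq t+\eta\}\subset\R^{2D}.
\end{align*}
Both contain the ball of radius $\eta/(2\sqrt d)$ about the origin, and both lie in
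the ball of radius $2\sqrt{2D}$. Let $h$ be the maximum of $t+\eta$ on $P_1$,
attained at $y^*$. We have $\vol P_2=\int_{P_1}(2(t+\eta))^D$, and
$t+\eta\geq h/2$ on $(y^*+P_1)/2$. Therefore
\[
h/2\leq(\vol P_2/\vol P_1)^{1/D}\leq2h .
\]
The two estimates of volume radii thus determine $h$ within a factor $16$.

In case (a), $h\geq1$. In case (b), take $y^*=(x,t)$. The point $x/h$ lies in
$[-1,1]^d$ and satisfies
\[
A(x/h)\leq b+\frac{\eta}{h}(\mathbf 1-b)\leq b+\frac{2\sqrt d\,\eta}{h}\mathbf 1 .
\]
This forces $h<2\sqrt d\,\eta/\nu=1/500$. Since $16/500<1/16$, the estimate of $h$
separates the two cases.
\end{proof}

\section{Discussion}

We have shown that the volume radius of a polytope, given by inequalities or by
vertices, can be approximated to any fixed relative accuracy with
polylogarithmically many linear programs. For tall dense inputs of polynomial
aspect ratio, the running time is nearly linear. For the inequality form, the
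converse reduction shows that the problem is equivalent to linear feasibility up
to logarithmic factors.

The exponent of $1/\eps$ is large. With our choices, $\kappa=\cO(q^3\eps^{-10})$
and the estimator makes $\tO(\kappa^6\eps^{-4})$ projections. We did not try to
optimize these bounds, and the algorithm is not practical as stated. In
particular, taking $\eps$ of order $1/d$ does not compete with the random-walk
methods of Table~\ref{tab:compare}. Reaching a constant factor on the volume
itself in nearly linear time would require new ideas, since the difference body,
the smoothing and the rounding each lose a fixed amount per coordinate.

Two further questions remain. Our bounds count real arithmetic operations, and we
have not analyzed bit complexity. Also, the polytopes in
Proposition~\ref{prop:converse} are not symmetric, so for sparse symmetric
polytopes an algorithm faster than linear programming may exist.

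\appendix

\section{Proof of Lemma \ref{lem:schneider}}\label{app:schneider}
\begin{proof}
For $u=(u_1,\ldots,u_p)$, let $f(u)=\vol\{x\in P:x+u_j\in P\text{ for all }j\}$.
By Fubini's theorem, $\int f=(\vol P)^{p+1}$. Put $t=1/(p+1)$, and let
$u=(1-t)u'$ with $u'\in Q$. Choose $y_0\in P$ with $y_0+u_j'\in P$ for all $j$.
By convexity, every $x\in(1-t)y_0+tP$ satisfies $x\in P$ and $x+u_j\in P$. Hence
$f\geq t^d\vol P$ on $(1-t)Q$, and
\[
(\vol P)^{p+1}\geq t^d(1-t)^{pd}\vol P\cdot\vol Q .
\]
The claim follows from $(1-t)^{-p}=(1+1/p)^p\leq e$.
\end{proof}

\section{Proof of Lemma \ref{lem:langevin}}\label{app:langevin}
\begin{proof}
Fix $t$ and write $U=U_t$ and $\|X\|_2=(\E|X|^2)^{1/2}$. The map
$u\mapsto u-\Pi(u)$ is $1$-Lipschitz and is the gradient of a convex function.
So $U$ is $1$-strongly convex, $\nabla U$ is $2\kappa$-Lipschitz, and
$\nabla U(0)=0$. For $X\sim\pi_t$, integration by parts gives
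\[
N=\E\ip{X}{\nabla U(X)}\geq\E|X|^2 .
\]
In particular, $\|\nabla U(X)\|_2\leq2\kappa\sqrt N$.

Let $X(s)$ be the stationary solution of $dX=-\nabla U(X)\,ds+\sqrt2\,dW$, where the
Brownian motion satisfies $W((k+1)h)-W(kh)=\sqrt h\,G_k$. For $0\leq s\leq h=\zeta^2$,
\[
\|X(kh+s)-X(kh)\|_2\leq2\kappa h\sqrt N+\sqrt{2hN}\leq\tfrac52\zeta\sqrt N .
\]
Subtracting the two recursions gives
\begin{align*}
Y_{k+1}-X((k+1)h)
&=\bigl[Y_k-h\nabla U(Y_k)\bigr]-\bigl[X(kh)-h\nabla U(X(kh))\bigr]\\
&\quad+ht\kappa\bigl(\hPi(Y_k)-\Pi(Y_k)\bigr)
+\int_0^h\bigl(\nabla U(X(kh+s))-\nabla U(X(kh))\bigr)\,ds .
\end{align*}
Since $h\leq1/(2\kappa)$, the map $u\mapsto u-h\nabla U(u)$ is $(1-h)$-Lipschitz.
Let $\Delta_k=\|Y_k-X(kh)\|_2$. Using \eqref{eq:proj}, the bound
$\|Y_k\|_2\leq\Delta_k+\sqrt N$, and $\kappa\zeta\leq1/2$, we obtain
\[
\Delta_{k+1}\leq(1-h)\Delta_k+h\kappa\zeta(\Delta_k+2\sqrt N)+5h\kappa\zeta\sqrt N
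\leq(1-h/2)\Delta_k+7h\kappa\zeta\sqrt N .
\]
As $\Delta_0\leq\sqrt N$ and $e^{-nh/2}\leq\zeta$, it follows that
$\Delta_n\leq15\kappa\zeta\sqrt N\leq\sqrt N$.

Set $X_j=X(nh)$, $\ a=Y_n-\hPi(Y_n)$ and $b=X_j-\Pi(X_j)$. Then $\|b\|_2\leq\sqrt N$, and
\[
\|a-b\|_2\leq\Delta_n+\zeta(\Delta_n+2\sqrt N)\leq18\kappa\zeta\sqrt N\leq\sqrt N .
\]
By the Cauchy--Schwarz inequality,
\[
\E|\widehat V_j-V(X_j)|\leq\frac\kappa2\|a-b\|_2\bigl(2\|b\|_2+\|a-b\|_2\bigr)
\leq27\kappa^2\zeta N\leq\delta N .
\]
We use independent initial points and Brownian motions for different $j$, so the
$X_j$ are independent.
\end{proof}

\section{Proof of Lemma \ref{lem:lp}}\label{app:lp}
We use two results of van den Brand et al.\ \cite[Theorems~1.1 and~1.2]{BLL21}.
Let $C\in\R^{m'\times d'}$, let $\nu'>0$, and let $W_0$ bound the absolute values of
all input numbers. Each of the following can be found with high probability in
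$\tO((m'd'+d'^{2.5})\log(W_0/\nu'))$ operations.
\begin{itemize}
\item[(i)] For a feasible program $\min\{c^Tx:C^Tx=b,\ l\leq x\leq u\}$, a point $x$
with $l\leq x\leq u$ and $\|C^Tx-b\|_\infty\leq\nu'$, whose cost exceeds the optimum
by at most $\nu'$. Here $W_0$ must also bound $\max_i(u_i-l_i)/\min_i(u_i-l_i)$.
\item[(ii)] A point $z$ that minimizes $\|Cz+c\|_1$ with additive error $\nu'$.
\end{itemize}

\begin{proof}
\emph{Inequality form.} On $K^k$, the function $\varphi$ equals a constant plus
$\sum_{l=1}^{J_1}\max\{0,g_l(y)\}$. Here $J_1\leq J_0(J+1)$, and the $g_l$ are affine
with $|g_l|\leq W_1=(2kdW)^{\cO(1)}$ on $K^k$. For $y\in\R^{kd}$, define
\begin{align*}
F(y)&=\frac12\sum_l\bigl(|g_l(y)|+|g_l(y)+W_1|-W_1\bigr),\\
\Phi(y)&=\frac{J_1W_1}{r}\sum_{j\leq k}\sum_{i\leq m}\bigl(|s_i(y_j)|+|s_i(y_j)-2|-2\bigr).
\end{align*}
Both are convex and nonnegative. On $K^k$, $F$ equals $\varphi$ up to a constant,
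and $\Phi$ vanishes because the slacks lie in $[0,2]$. Use (ii) to find $\hat y$
that minimizes $F+\Phi$ with additive error $\nu$. Let
$v=\max_{i,j}\max\{0,-s_i(\hat y_j)\}$, $\ \theta=v/(r+v)$ and $y=(1-\theta)\hat y$.
Since $s_i(0)\geq r$, we have $y\in K^k$. Moreover,
\[
F(y)\leq F(\hat y)+\theta F(0)\leq F(\hat y)+\frac vrJ_1W_1
\leq F(\hat y)+\Phi(\hat y)\leq\min_{K^k}F+\nu .
\]

\emph{Vertex form.} Introduce variables $y_j\in[-1,1]^d$ and $\alpha_{ji}\in[0,1]$
for $j\leq k$, with the equations $y_j=\sum_i\alpha_{ji}v_i$ and $\sum_i\alpha_{ji}=1$.
Let $W_1=kdW+W+1$. For each $j\leq J_0$, split $[-W_1,W_1]$ at the breakpoints of
$\varphi_j$. For each piece introduce a variable $z_{jl}$ that lies between zero and
the length of the piece, with the slope on that piece as its cost. Add the equation
$\ip{c_j}{y}=-W_1+\sum_lz_{jl}$.

By convexity, the cost of the variables $z_{jl}$ is at least
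$\varphi_j(-W_1+\sum_lz_{jl})-\varphi_j(-W_1)$. Equality holds when the pieces are
filled from left to right. So the optimum equals $\min_{K^k}\varphi$ up to a known
constant. The program has $\cO(km+J_0J)$ variables and $\cO(kd)$ equations.

Solve it by (i) with $\nu'<1/2$. Rescale each vector $\alpha_j$ to have sum one, and
recompute $y_j=\sum_i\alpha_{ji}v_i\in K$. This changes each coordinate of $y$ by at
most $2\nu'$. Each $\varphi_j$ is $W$-Lipschitz, so
$\varphi(y)\leq\min_{K^k}\varphi+\cO(J_0kdW^2)\nu'$. It remains to choose $\nu'$ so
that the last term is at most $\nu$.
\end{proof}

\section{Proof of Lemma \ref{lem:start}}\label{app:start}
\begin{proof}
Let $\psi$ interpolate $\log_2$ linearly between consecutive integer powers of two.
It is concave and increasing, it satisfies $\log_2t-1\leq\psi(t)\leq\log_2t$, and
its slope at $t$ is at most $2/t$. Put $t_i(y)=s_i(y)+r$, which lies in $[r,3]$ on
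$K$. The function $\psi$ has $\cO(L)$ pieces on this interval. By
Lemma~\ref{lem:lp}, we can find $x\in K$ that maximizes $\sum_i\psi(t_i(x))$ with
additive error $1$, at the stated cost.

Fix $y\in K$ and an index $i$. Let $\theta=1/(2m+1)$ and $x'=(1-\theta)x+\theta y$.
For each $j\neq i$ we have $t_j(x')\geq(1-\theta)t_j(x)$, and so
\[
\psi(t_j(x'))\geq\psi(t_j(x))-\frac{2\theta}{1-\theta}=\psi(t_j(x))-\frac1m .
\]
Also $t_i(x')\geq\theta t_i(y)$. The near-optimality of $x$ now gives
\[
1\geq-1+\log_2\bigl(\theta t_i(y)\bigr)-1-\log_2t_i(x).
\]
Hence $t_i(y)\leq8(2m+1)t_i(x)\leq24m\,t_i(x)$. Finally, set $x^0=x/2$. Since
$s_i(0)\geq r$, we have $s_i(x^0)\geq t_i(x)/2\geq r/2$. Therefore
$s_i(y)\leq48m\,s_i(x^0)\leq e^qs_i(x^0)$.
\end{proof}

\end{document}
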